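\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thmAB}{Theorem}
\renewcommand{\thethmAB}{\Alph{thmAB}}
\newtheorem{corAB}[thmAB]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\gra}{\operatorname{graph}}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\Sq}{\operatorname{Sq}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\two}{{\natural 2}}

\title[Length minimizing paths without an energy bound]
{Length minimizing Hamiltonian paths without an energy bound}
\author{Claude}
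\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a closed symplectic manifold, fix a Weinstein chart of the diagonal that is
compatible with exchanging the two factors. We prove that every Hamiltonian
diffeomorphism engulfable in this chart has Hofer norm and mod $2$ spectral
norm equal to the oscillation of its generating function, however large the
oscillation is. We also prove that an autonomous flow with no nonconstant
contractible periodic orbit of period less than $2$ minimizes length up to time
$1$ among all paths, in all homotopy classes. The constant $2$ is sharp. The
proofs play the concavity of the total bar length against Smith inequalities
in equivariant Floer theory.
\end{abstract}
\maketitle

\section{Introduction}

We first prove a result in Hamiltonian Floer theory, Theorem \ref{thm:A},
about paths whose fixed points never bifurcate and whose actions grow
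linearly. An algebraic statement, Proposition \ref{prop:alg}, shows that the
total bar length is concave along such a path. If the path joins $\phi^{-1}$
to $\phi$ symmetrically, a Smith inequality forces this concave function to be
linear, and linearity controls the spectral invariants. From this we compute
the Hofer and spectral norms on a $C^1$-open neighborhood of the identity whose
definition involves no bound on energy. See Theorem \ref{thm:B} and Corollary
\ref{cor:C}. Autonomous flows are treated in Corollary \ref{cor:D}.

Flatness of the Hofer metric near the identity is due to Bialy and Polterovich
\cite{BP} for $\R^{2n}$, and to Lalonde and McDuff \cite{LM} and McDuff
\cite{McD} in general. Oh \cite{Oh1} obtained it for the spectral metric. These
results concern $C^1$-small maps. Spaeth \cite{Sp} extended the computation of
both norms to engulfable maps whose generating function satisfies
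\begin{equation}\label{eq:old}
\osc S<\sigma(M,\omega)/2,
\end{equation}
where $\sigma(M,\omega)$ is the minimal area of a nonconstant
pseudo-holomorphic sphere. We remove (\ref{eq:old}) altogether when the chart
is symmetric. Symmetric charts exist on every closed symplectic manifold. For
arbitrary charts we show that (\ref{eq:old}) cannot be improved.

\subsection{Statement of Theorem \ref{thm:A}}

Let $(M,\omega)$ be a closed connected symplectic manifold. Hamiltonians are
not normalized. We write $H\#K$ and $\overline H$ for the usual generators of
the composed and inverse flows, and
$$
\|H\|=\int_0^1\osc H_t\,dt,\qquad
\|\phi\|_{Hofer}=\inf_{H\mapsto\phi}\|H\|.
$$
Let $V$ be the Floer homology of $M$ over the universal Novikov field with
ground field $\F_2$. It is an algebra with product $*$ and unit $1$, and each
$a\in V$ has spectral invariants $c(a;H)$. The spectral length and norm are
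$$
\gamma(H)=c(1;H)+c(1;\overline H),\qquad
\gamma(\phi)=\inf_{H\mapsto\phi}\gamma(H),
$$
and $\gamma(H)\le\|H\|$. Both infima range over all homotopy classes of paths.
On a general closed manifold, mod $2$ Floer theory and its equivariant version
are provided by the recent preprint of Bai and Xu \cite{BX}, on which our
results rest in this generality. What we use is listed in Section
\ref{sec:input}.

Suppose $H_t$ generates a path $\{\phi_t\}_{|t|\le1}$ with $\phi_0=\id$. For
$s,t\in[-1,1]$ put
$$
H^{s,t}_r=(t-s)H_{s+r(t-s)},\qquad r\in[0,1].
$$
The time-one map of $H^{s,t}$ is $\phi_t\phi_s^{-1}$.

\begin{definition}\label{def:straight}
Let $S$ be a Morse function. The path is \textup{straight with profile $S$} if
\begin{enumerate}
\item $H_0=S$ and $\osc H_t=\osc S$ for all $t$;
\item each critical point $x$ of $S$ is critical for every $H_t$, with
$H_t(x)=S(x)$;
\item for $s\ne t$ the contractible $1$-periodic orbits of $H^{s,t}$ are the
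critical points of $S$, and they are nondegenerate;
\item $\phi_{-t}=\phi_t^{-1}$ for all $t$.
\end{enumerate}
\end{definition}

\begin{thmAB}\label{thm:A}
Let $\{\phi_t\}$ be straight with profile $S$. If $a,b\in V$ satisfy $a*b=1$,
then
\begin{equation}\label{eq:A}
c(a;H^{0,1})+c(b;H^{1,0})\ \ge\ \osc S.
\end{equation}
Consequently $\gamma(\phi_1)=\|\phi_1\|_{Hofer}=\osc S$.
\end{thmAB}

The case $a=b=1$ says that the path is minimal in its homotopy class. The other
invertible elements account for the other homotopy classes. Section
\ref{sec:A} contains the proof.

The main outside ingredient is Shelukhin's Smith inequality for the total bar
length \cite{Sh}. It is built on the equivariant product of Seidel \cite{Se2}
and Shelukhin and Zhao \cite{ShZ}; see \cite{AL,BX,BSWX} for its extensions.
We need it also for a pair of Hamiltonians, Proposition \ref{prop:smith}. The
exchange of factors in $M\times M$ was used to study the Floer theory of the
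diagonal by Fukaya, Oh, Ohta and Ono \cite{FOOO}.

\subsection{Theorem \ref{thm:B} and its consequences}

A Weinstein chart is a symplectomorphism $\Phi:\U\to\V$ from a neighborhood of
the diagonal in $(M\times M,-\omega\oplus\omega)$ to a neighborhood of the zero
section of $T^*M$, with $\Phi(x,x)=(x,0)$. We call it \emph{symmetric} if $\U$
is invariant under $(x,y)\mapsto(y,x)$ and
$$
\Phi(x,y)=(m,p)\quad\Longrightarrow\quad\Phi(y,x)=(m,-p).
$$
The normal form for an antisymplectic involution along its fixed set \cite{Me}
shows that symmetric charts exist. On a torus, the midpoint and difference
coordinates give one.

Let $\D$ be the set of $S\in C^\infty(M)$ such that, for each $t\in[0,1]$,
$$
\gra(t\,dS)=\Phi(\gra\phi_{tS})
$$
for some diffeomorphism $\phi_{tS}$ with graph in $\U$. The set $\D$ is open in
the $C^2$-topology and star-shaped about $0$. The maps $\phi_S$ are the
\emph{engulfable} diffeomorphisms of \cite{Oh1,Sp}. We have made explicit the
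requirement, needed there to define the path, that the intermediate Lagrangians
be graphs.

\begin{thmAB}\label{thm:B}
Let $\Phi$ be a symmetric chart on any closed symplectic manifold. For every
$S\in\D$, degenerate or not,
$$
\gamma(\phi_S)=\|\phi_S\|_{Hofer}=\osc S .
$$
The path $\{\phi_{tS}\}_{t\in[0,1]}$ minimizes Hofer length and spectral length
among all paths with the same endpoints.
\end{thmAB}

To see the gain over (\ref{eq:old}), take $M=S^2\times T^2$ with a product
chart, and let $S$ be a fixed nonconstant $C^1$-small function of one
coordinate on $T^2$. Then $\phi_{tS}$ is a shear, so a $C^2$-neighborhood of
$S$ lies in $\D$. On it $\osc S/\sigma(M,\omega)$ is as large as we like once
the sphere is small.

The spectral norm in \cite{Sp} has rational coefficients and ours has
coefficients mod $2$. The statements about the Hofer norm do not involve this
choice. We do not consider the homological area, which also appears in
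\cite{Sp}.

\begin{corAB}\label{cor:C}
For a symmetric chart, $\{\phi_S:S\in\D\}$ is a path-connected $C^1$-open
neighborhood of the identity in $\Ham(M,\omega)$. If $rS_0+t(S_1-S_0)\in\D$ for
all $r,t\in[0,1]$, then
$$
\gamma(\phi_{S_1}\phi_{S_0}^{-1})=\|\phi_{S_1}\phi_{S_0}^{-1}\|_{Hofer}
=\osc(S_1-S_0).
$$
In particular $S\mapsto\phi_S$ is isometric on a $C^2$-neighborhood of every
point of $\D$, and on every convex set $\mathcal C\ni0$ with
$\mathcal C-\mathcal C\subset\D$.
\end{corAB}

\begin{corAB}\label{cor:D}
Let $H$ be an autonomous Hamiltonian on a closed symplectic manifold, with no
nonconstant contractible periodic orbit of period less than $2$. Then
$$
\gamma(\phi^1_H)=\|\phi_H^1\|_{Hofer}=\osc H.
$$
The number $2$ cannot be replaced by a smaller one.
\end{corAB}

If there are no such orbits of period at most $1$, the flow is known to be
minimal \emph{in its homotopy class}. See McDuff and Slimowitz \cite{MS}, Entov
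\cite{En}, Oh \cite{Oh2}, Schlenk \cite{Sch} and Usher \cite{U}. The results on
minimality among all paths that we know of assume asphericity \cite{LM,KL},
concern special manifolds such as $S^2$ \cite{LM}, or require the path to be
short \cite{McD,Oh1,Sp}.

\section{Norms and exterior powers}\label{sec:alg}

Let $k$ be a field of characteristic two. The Novikov field $\Lambda_k$
consists of the series $\sum a_iT^{\lambda_i}$ with $a_i\in k$,
$\lambda_i\in\R$ and $\lambda_i\to\infty$. Its valuation $\nu$ is the smallest
exponent. A \emph{norm} on a finite dimensional $\Lambda_k$-space $X$ is a
function $\ell:X\to\R\cup\{-\infty\}$ for which some basis satisfies
$$
\ell\Big(\sum\lambda_ix_i\Big)=\max_i\big(\ell(x_i)-\nu(\lambda_i)\big),
\qquad \ell(x_i)\in\R .
$$
Such a basis is \emph{orthogonal}, and we call $\ell(v)$ the level of $v$.

We use two facts from Usher and Zhang \cite[Sections 2 and 3]{UZ}. A subspace
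has an orthogonal basis that extends to one of $X$. A linear map $A:X\to Y$ of
rank $r$ admits orthogonal bases with $Ax_i=y_i$ for $i\le r$ and $Ax_i=0$ for
$i>r$. In particular, two norms on one space have a common orthogonal basis.

Duals, direct sums, tensor products and exterior powers inherit norms, for
which the induced bases are orthogonal. We have
$\ell(v_1\wedge\dots\wedge v_j)\le\sum\ell(v_i)$. For a subspace $W$ let $\xi_W$
be a generator of its top exterior power. The \emph{volume} of $\ell$ is
$\vol\ell=\ell(\xi_X)$; changing $\xi_X$ adds the same constant to all volumes.
Extending an orthogonal basis of $W$ shows that the quotient norm $\bar\ell$ on
$X/W$ satisfies
\begin{equation}\label{eq:quot}
\bar\ell(\bar v_1\wedge\dots\wedge\bar v_j)
=\ell(v_1\wedge\dots\wedge v_j\wedge\xi_W)-\ell(\xi_W).
\end{equation}
For $A$ as above define
$$
\beta(A)=\sum_{i\le r}\big(\ell(x_i)-\ell(y_i)\big)
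=-\ell\big(\textstyle\bigwedge^rA\big).
$$
In any orthogonal bases this reads
\begin{equation}\label{eq:minors}
\beta(A)=\min_{|I|=|J|=r}\Big(\nu(\det A_{IJ})+\sum_{j\in J}\ell(x_j)
-\sum_{i\in I}\ell(y_i)\Big).
\end{equation}
If $A$ is the differential of a filtered complex $C$, then $\beta(A)$ is the
\emph{total bar length}, also written $\beta(C)$. Homology carries the quotient
norm of cycles by boundaries.

A family of norms $\ell_\tau$, with $\tau$ in an interval, is \emph{affine} if
one basis is orthogonal for all $\tau$ and its levels are affine functions of
$\tau$. The level of any fixed vector, or element of an exterior power of $X$
or $X^*$, is then a maximum of affine functions and so is convex.

\begin{prop}\label{prop:alg}
Let $\ell_\tau$ be an affine family on $X$.
\begin{enumerate}
\item For a subspace $W$, the volume of the quotient norm on $X/W$ is concave
in $\tau$. If it is affine, the level of each element of $X/W$ is convex in
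$\tau$.
\item For a differential $\partial$ on $X$, the function $\beta_\tau(\partial)$
is concave. If it is affine, the norm on homology has affine volume and the
level of each homology class is convex in $\tau$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) By (\ref{eq:quot}) the volume is $\ell_\tau(\xi_X)-\ell_\tau(\xi_W)$ up to a
constant. The first term is affine and $\ell_\tau(\xi_W)$ is convex. If the
volume is affine then so is $\ell_\tau(\xi_W)$, and (\ref{eq:quot}) with $j=1$
gives the convexity.

(2) Let $Z$ and $B$ be the cycles and boundaries, and $r=\dim B$. Then
$\bigwedge^r\partial=\eta\otimes\xi_B$, where $\eta$ generates the top exterior
power of the annihilator of $Z$. Thus
$$
\beta_\tau(\partial)=-\ell_\tau(\eta)-\ell_\tau(\xi_B)
$$
is a sum of two concave functions. If it is affine, both are affine. The level
of the class of a cycle $z$ is $\ell_\tau(z\wedge\xi_B)-\ell_\tau(\xi_B)$, which
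is then convex. Up to a common factor, the coordinates of $\eta$ are those of
$\xi_Z$ on the complementary index sets. Hence
$\ell_\tau(\xi_Z)-\ell_\tau(\eta)-\ell_\tau(\xi_X)$ is constant, and the volume
$\ell_\tau(\xi_Z)-\ell_\tau(\xi_B)$ of the homology is affine.
\end{proof}

\begin{lemma}\label{lem:affine}
Let $c_\tau$, $\tau\in[0,2]$, be norms on one space. If $\vol c_\tau$ is affine
and $c_\tau(a)$ is convex for every $a\neq0$, then the family is affine.
\end{lemma}

\begin{proof}
Choose $e_1,\dots,e_m$ orthogonal for both $c_0$ and $c_2$. In
$$
c_\tau(e_1\wedge\dots\wedge e_m)\le\sum c_\tau(e_i)
\le\sum\big((1-\tfrac\tau2)c_0(e_i)+\tfrac\tau2c_2(e_i)\big)
$$
the outer terms are affine and agree at $\tau=0,2$. So equality holds
throughout, and each $c_\tau(e_i)$ is affine. If $a=\sum\lambda_ie_i$, replacing
$e_j$ by $a$ in the wedge product gives
$\sum_ic_\tau(e_i)-\nu(\lambda_j)\le c_\tau(a)+\sum_{i\ne j}c_\tau(e_i)$. Thus
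$c_\tau(a)\ge c_\tau(\lambda_je_j)$ for all $j$, which is orthogonality.
\end{proof}

For two norms $c_+,c_-$ on one space put
$$
(c_+\sqcap c_-)(a)=\min_{a=a_++a_-}\max\big(c_+(a_+),c_-(a_-)\big).
$$
This is the quotient of the direct sum norm by the kernel of addition. A common
orthogonal basis for $c_\pm$ is orthogonal for $c_+\sqcap c_-$, and each basis
vector has the smaller of its two levels.

\begin{lemma}\label{lem:cone}
Let $f_\pm:C_\pm\to E$ be quasi-isomorphisms of filtered complexes that do not
raise levels. Identify the three homologies, and call their norms $c_\pm$ and
$c_E$. If $Q$ is the cone of $f_++f_-:C_+\oplus C_-\to E$, then
$$
\big|\beta(Q)-\beta(C_+)-\beta(C_-)-\vol(c_+\sqcap c_-)+\vol c_E\big|
\le\beta(E).
$$
\end{lemma}

\begin{proof}
Pass to the unit balls $\{\ell\le0\}$, which are finite free modules over the
valuation ring $R$. A finitely presented torsion $R$-module is a sum of modules
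$R/T^{\lambda_i}$, and its length $\sum\lambda_i$ is additive in exact
sequences. The total bar length is the length of the torsion in the homology of
the unit ball.

Let $\varphi$ be the map induced by $f_++f_-$ on these homologies. Its cokernel
is torsion. By the long exact sequence, $\beta(Q)$ is the length of
$\operatorname{coker}\varphi$ plus that of the torsion of $\ker\varphi$. The
latter torsion is the kernel of $\varphi$ on torsion submodules, so its length
lies between $\beta(C_+)+\beta(C_-)-\beta(E)$ and $\beta(C_+)+\beta(C_-)$.
Modulo torsion, the image of $\varphi$ is the unit ball of $c_+\sqcap c_-$. It
has colength $\lambda=\vol(c_+\sqcap c_-)-\vol c_E$ in that of $c_E$. So the
length of $\operatorname{coker}\varphi$ lies between $\lambda$ and
$\lambda+\beta(E)$.
\end{proof}

From now on $\Lambda=\Lambda_{\F_2}$ and $\K=\F_2((\theta))$. Let
$\Lambda_{\F_2[[\theta]]}\subset\Lambda_\K$ be the ring of series with
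coefficients in $\F_2[[\theta]]$.

\begin{lemma}\label{lem:special}
Let $A$ be a matrix over $\Lambda_{\F_2[[\theta]]}$, and let $A_0$ be the
matrix over $\Lambda$ obtained by setting $\theta=0$. Regard both as maps
between orthogonal bases with the same levels. If they have equal rank, then
$\beta(A_0)\ge\beta(A)$.
\end{lemma}

\begin{proof}
Setting $\theta=0$ cannot lower the valuation of a minor. Apply
(\ref{eq:minors}).
\end{proof}

\section{The Proof of Theorem \ref{thm:A}}\label{sec:A}

\subsection{Floer theory}\label{sec:input}

Our conventions are $\iota_{X_H}\omega=-dH$ and
$\mathcal A_H(x,w)=\int H_t(x(t))\,dt-\int w^*\omega$. Hamiltonians are made
periodic by a fixed reparametrization of time. Only contractible orbits are
considered, and nondegeneracy refers to them. The complex $CF(H)$ over
$\Lambda$ has an orthogonal basis consisting of one capped orbit for each
orbit, with level equal to the action. Write $\beta(H)=\beta(CF(H))$.

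We use the following four parts of the theory. They are standard for monotone
manifolds; see \cite{Sh,Se2,Oh1}. For arbitrary $M$ we use the construction of
\cite{BX}, translated into homological conventions. Besides the cited theorems,
we use two features of that construction: its counts are attached to the usual
compactified moduli spaces, as described in (F1), and its equivariant maps are
Borel deformations of the ordinary ones, as described in (F4).

\smallskip\noindent
\textbf{(F1) Operations} \cite[Theorems A--F]{BX}. Continuation maps identify
the homologies of all the complexes $CF(H)$ with one space $V$. The pants
product makes $V$ an associative unital algebra, and the PSS map is an
isomorphism $H_*(M;\Lambda)\to V$. Each coefficient of these operations is the
virtual count of a compactified moduli space. It is zero if the space is empty.
It is the ordinary count mod $2$ if the space is a finite set of regular
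solutions without breaking or bubbles.

\smallskip\noindent
\textbf{(F2) Estimates} \cite[Section 1.3]{BX}. Continuation from $H$ to $K$
raises levels by at most $\int\max(K_t-H_t)\,dt$. Continuation there and back
is homotopic to the identity by a homotopy raising levels by at most $\|H-K\|$.
The norm on $V$ induced by $CF(H)$ is $c(\,\cdot\,;H)$. It extends continuously
to all $H$, and
$$
c(a;H)-c(a;K)\le\int\max(H_t-K_t)\,dt,\qquad
c(a*b;H\#K)\le c(a;H)+c(b;K).
$$
The number $\beta(H)$ depends only on the homotopy class of the path with fixed
endpoints, and $c(a;H)$ only on this class and the mean value of $H$. For
nondegenerate Hamiltonians with at most $N$ orbits,
$|\beta(H)-\beta(K)|\le2N\|H-K\|$ and $\beta(H)\le2N\|H\|$. For nondegenerate
$H$ and fixed $a\ne0$, the number $c(a;H)$ lies in a countable set determined
by $a$ and the action spectrum.

\smallskip
By (\ref{eq:minors}), $\beta(H)$ also lies in a countable set determined by the
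spectrum. Hence
\begin{equation}\label{eq:const}
\parbox{0.82\textwidth}{$c(a;H)$ and $\beta(H)$ are constant along a smooth
family of nondegenerate Hamiltonians with constant action spectrum.}
\end{equation}

\smallskip\noindent
\textbf{(F3) Thick and thin} \cite[Sections 7 and 8]{SZ},
\cite[Section 9]{Oh1}. Let $f$ be a Morse function, and choose a compatible $J$
for which the gradient flow is Morse--Smale. There is $\hbar>0$ such that for
small $\epsilon>0$ the following holds. Every solution on a cylinder, plane or
pair of pants with Hamiltonian terms built from $\epsilon f$ either has energy
at least $2\hbar$ or is \emph{thin}, meaning compatible with the constant
cappings. The thin cylinders of index one are the gradient lines, and they are
regular. Use the constant cappings as a basis. Modulo $T^\hbar$ the
differential is the Morse differential, and on homology the PSS map is the
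identity and the product is the intersection product. Thin solutions have no
bubbles, so this does not involve virtual techniques.

\smallskip
It follows that $\ell_0=c(\,\cdot\,;0)$ is the standard norm of
$H_*(M;\Lambda)$, and that $1=[M]+v$ with $\ell_0(v)<0$. We normalize volumes on
$V$ by $\vol\ell_0=0$. The point class $p$ is represented in $CF(\epsilon f)$
by a global minimum of $f$ plus multiples of $T^\hbar$. Therefore
\begin{equation}\label{eq:point}
\ell_0(p)=0,\qquad c(p;\epsilon f)\le\epsilon\min f
\quad\text{for small }\epsilon>0.
\end{equation}

\smallskip\noindent
\textbf{(F4) Equivariant theory} \cite[Theorems I, J, M]{BX}; see also
\cite[Theorem 2.19]{BSWX}. Put $H^\two_t=2H_{2t}$, and suppose $H$ and $H^\two$
are nondegenerate. There is a Tate complex $\widehat{CF}(H)$ over $\Lambda_\K$
with the same generators and levels as $CF(H^\two)$. Its differential and
continuation maps have entries in $\Lambda_{\F_2[[\theta]]}$. They satisfy the
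action estimates of the ordinary maps for $H^\two$, and they reduce to ordinary
maps at $\theta=0$. Continuation identifies all the homologies with one space
$\widehat V$. The equivariant pants product, from the Tate complex of
$CF(H)\otimes CF(H)$ to $\widehat{CF}(H)$, is a filtered quasi-isomorphism and
is compatible with continuation.

\smallskip
Splitting $CF(H)$ into bars, as in \cite{Sh}, gives the form of (F4) that we
need. First,
$$
\beta(\widehat{CF}(H))=2\beta(H).
$$
Second, $a\mapsto a\otimes a$ induces an additive map $\Sq:V\to\widehat V$,
independent of $H$, with $\Sq(\lambda a)=\lambda^2\Sq(a)$. It takes a basis
orthogonal for $c(\,\cdot\,;H)$ to a basis orthogonal for the norm induced by
$\widehat{CF}(H)$, and it doubles the levels of the basis vectors.

\subsection{Smith inequalities and loops}

For nondegenerate $H_+$ and $H_-$ set
$$
\mathcal B(H_+,H_-)=\beta(H_+)+\beta(H_-)
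+\vol\big(c(\,\cdot\,;H_+)\sqcap c(\,\cdot\,;H_-)\big).
$$

\begin{prop}\label{prop:smith}
If $H_\pm$ and $H_\pm^\two$ are nondegenerate, then
$$
\beta(H_\pm^\two)\ge2\beta(H_\pm),\qquad
\mathcal B(H_+^\two,H_-^\two)\ge2\mathcal B(H_+,H_-).
$$
\end{prop}

\begin{proof}
The first inequality is Shelukhin's. Since $\dim\widehat V=\dim V$, the
differentials of $\widehat{CF}(H_\pm)$ and $CF(H_\pm^\two)$ have equal rank,
and Lemma \ref{lem:special} applies.

Adding the same constant to $H_+$ and $H_-$ changes both sides of the second
inequality equally, so assume $H_\pm\ge1$. Let $G=\epsilon f$, with $f$ Morse
and $\epsilon$ small. Equivariant continuation gives a map
$$
\widehat{CF}(H_+)\oplus\widehat{CF}(H_-)\longrightarrow\widehat{CF}(G)
$$
that does not raise levels. Let $\widehat Q$ be its cone and $Q$ the complex
obtained at $\theta=0$. Both have homology of dimension $\dim V$, so
$\beta(Q)\ge\beta(\widehat Q)$ by Lemma \ref{lem:special}.

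Measure volumes on $\widehat V$ with the image under $\Sq$ of a basis that
normalizes volumes on $V$. By (F4) each of the Tate norms has twice the volume
of the corresponding norm on $V$. Applying $\Sq$ to a common orthogonal basis
for $c(\,\cdot\,;H_\pm)$ shows that the same holds for their
$\sqcap$-product. Lemma \ref{lem:cone}, applied to $Q$ and to $\widehat Q$, now
gives
\begin{multline*}
\mathcal B(H_+^\two,H_-^\two)-\vol c(\,\cdot\,;G^\two)+\beta(G^\two)
\ \ge\ \beta(Q)\ \ge\ \beta(\widehat Q)\\
\ge\ 2\mathcal B(H_+,H_-)-2\vol c(\,\cdot\,;G)-2\beta(G).
\end{multline*}
The terms involving $G$ tend to zero with $\epsilon$.
\end{proof}

The next lemma is a form of Seidel's construction \cite{Se1}. We include a
proof that uses only (F1)--(F3), since we need it mod $2$ on an arbitrary
manifold.

\begin{lemma}\label{lem:loop}
Let $H$ and $K$ have the same time-one map, and let $\delta>0$. There are
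$a,b\in V$ with
$$
a*b=1,\qquad c(a;H)+c(b;\overline H)\le\gamma(K)+\delta .
$$
\end{lemma}

\begin{proof}
After a reparametrization, $L=H\#\overline K$ generates a smooth loop $g_t$.
The triangle inequality gives $c(a;H)\le c(a;L)+c(1;K)$ and
$c(b;\overline H)\le c(1;\overline K)+c(b;\overline L)$. So it suffices to
arrange $a*b=1$ and $c(a;L)+c(b;\overline L)\le\delta$.

Choose $f,J,\hbar$ as in (F3), where $f$ has a single local maximum $m$. On the
pair of pants $\Sigma$ choose a closed one-form $\alpha$ equal to $dt$ on the
two input ends and to $2\,dt$ on the output end. Consider the equation
\begin{equation}\label{eq:pants}
(du-X_{\epsilon f}\otimes\alpha)^{0,1}=0 .
\end{equation}
Its Hamiltonian connection is flat, so the energy of a solution is its drop in
action. A thin solution of index zero with inputs $m,m$ has output of maximal
Morse index, namely $m$. It has zero energy and is therefore constant. The
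constant solution is regular: the same energy identity, applied to the
linearized equation, shows that the kernel vanishes.

Choose $\vartheta:\Sigma\to S^1$ equal to $t$, $-t$ and $0$ on the three ends.
The substitution $u(z)\mapsto g_{\vartheta(z)}u(z)$ transforms
(\ref{eq:pants}) into a pants equation with a flat connection. Its ends carry
$L\#\epsilon f$, $L'\#\epsilon f$ and $2\epsilon f$, where $L'_t=-L_{-t}$, with
the transformed almost complex structures. The loop of $L'$ is homotopic to
that of $\overline L$, with the same mean value. Orbits of a Hamiltonian loop
are contractible. So the substitution identifies the generators and the moduli
spaces, on $\Sigma$ and on the cylinders, and it preserves energy, index and
regularity.

Rescale the generators of the two input complexes by powers of $T$ so that the
one corresponding to a critical point $x$ has level $\epsilon f(x)$.
Corresponding solutions then carry the same power of $T$. By (F1) and (F3),
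both input differentials equal the Morse differential modulo $T^\hbar$, and the
product of $m$ with $m$ is $m$ modulo $T^\hbar$.

These differentials have the same rank as the Morse differential, since
$\dim V=\dim H_*(M;\F_2)$. Solving with a maximal invertible minor, we can
therefore correct the Morse cycle $m$ by multiples of $T^\hbar$ to a cycle in
each input complex. Let $a$ and $b'$ be the classes of these cycles. For small
$\epsilon$ both cycles have level $\epsilon\max f$, so
$$
c(a;L)+c(b';\overline L)\le2\epsilon\osc f .
$$
Their product is $m$ modulo $T^\hbar$. Hence $a*b'=1+v$ with $\ell_0(v)<0$. The
geometric series provides an inverse $w$ of $1+v$ with $\ell_0(w)=0$. Take
$b=b'*w$. Then $c(b;\overline L)\le c(b';\overline L)$, and it remains to choose
$\epsilon$ small.
\end{proof}

\subsection{Linearity along a straight path}

Let $\{\phi_t\}$ be straight with profile $S$. The reversed path
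$\{\phi_{-t}\}$ is straight with profile $-S$, so everything proved below
applies to it too. For $\tau\in[0,2]$ write
$$
H^\tau=H^{-\tau/2,\,\tau/2},\qquad c_\tau=c(\,\cdot\,;H^\tau).
$$
For $\tau>0$ put $\beta(\tau)=\beta(H^\tau)$. By (F2) this extends continuously
with $\beta(0)=0$.

The constant orbit $x$ of $H^{s,t}$, with its constant capping, has action
$(t-s)S(x)$. By (\ref{eq:const}), the invariants $c(\,\cdot\,;H^{s,t})$ and
$\beta(H^{s,t})$ depend only on $t-s$.

We claim that
\begin{equation}\label{eq:double}
c\big(\,\cdot\,;(H^{0,1})^\two\big)=c_2,\qquad
\beta\big((H^{0,1})^\two\big)=\beta(2).
\end{equation}
This is where the symmetry (4) of Definition \ref{def:straight} is used. The
Hamiltonian $H^{-1,1}$ generates the path $\phi_{1-r}^{-1}\phi_1$ followed by
$\phi_r\phi_1$, with $r\in[0,1]$. The first piece is homotopic to $\phi_r$ with
fixed endpoints, through $\phi_{(1-r)u}^{-1}\phi_{r+(1-r)u}$. The symmetry also
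gives $H_{-t}=H_t\circ\phi_t$ up to a constant, and evaluation at a critical
point of $S$ shows that the constant is zero. So $H^{-1,1}$ and
$(H^{0,1})^\two$ generate homotopic paths and have equal mean values. In
particular the latter is nondegenerate, and (\ref{eq:double}) follows from
(F2).

Let $\ell_\tau$, for $\tau>0$, be the norm on the $\Lambda$-span of the critical
points of $S$ for which they are orthogonal with levels $\tau S(x)$. This is an
affine family.

\begin{lemma}\label{lem:local}
Let $\tau_0\in(0,2)$. For all $\tau$ near $\tau_0$, continuation is an
isometric isomorphism of complexes from $CF(H^\tau)$ to
$(CF(H^{\tau_0}),\ell_\tau)$.
\end{lemma}

\begin{proof}
Fix $J$. Choose $\delta>0$ so that every nonconstant $J$-holomorphic sphere,
and every nonconstant Floer cylinder of $H^{\tau_0}$, has energy greater than
$2\delta$. Let $f:CF(H^\tau)\to CF(H^{\tau_0})$ and $g$ be the continuation
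maps in the two directions, defined by linear homotopies.

As $\tau\to\tau_0$, the continuation equations converge smoothly to the Floer
equation of $H^{\tau_0}$. By Gromov--Floer compactness, for $\tau$ near
$\tau_0$ each element of energy at most $\delta$ in their compactified moduli
spaces lies in a small ball around a critical point. Indeed, any nonconstant
component of a limit would have energy above $2\delta$. Such an element joins a
critical point to itself and has zero area. The energy of any element differs
from its drop in $\ell_{\tau_0}$ by $O(|\tau-\tau_0|)$. Thus (F1) gives
$$
f=D+N,\qquad g=D'+N',
$$
where $D,D'$ are diagonal matrices over $\F_2$, and $N,N'$ lower
$\ell_{\tau_0}$ by at least $\delta/2$.

The differential of $CF(H^{\tau_0})$ lowers levels by at least $2\delta$, and
$fg$ is homotopic to the identity by a homotopy that raises levels by
$O(|\tau-\tau_0|)$. So $fg-\id$ strictly lowers $\ell_{\tau_0}$. Hence
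$DD'=\id$, and $D=\id$. If also $|\tau-\tau_0|\osc S<\delta/2$, then $N$
strictly lowers $\ell_\tau$, and $f=\id+N$ is an isometry for $\ell_\tau$.
\end{proof}

\begin{prop}\label{prop:linear}
The function $\beta(\tau)$ is linear on $[0,2]$, and $c_\tau$,
$\tau\in[0,2]$, is an affine family of norms on $V$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:local} and Proposition \ref{prop:alg}(2), $\beta$ is concave
near each point of $(0,2)$. Being continuous, it is concave on $[0,2]$. On the
other hand $\beta(0)=0$, and Proposition \ref{prop:smith} with
(\ref{eq:double}) gives $\beta(2)\ge2\beta(1)$. So $\beta$ is linear.

The isomorphisms of Lemma \ref{lem:local} induce the identity of $V$. The
second half of Proposition \ref{prop:alg}(2) therefore shows that $\vol c_\tau$
is locally affine and that each $c_\tau(a)$ is locally convex. By continuity
these properties hold on all of $[0,2]$. Apply Lemma \ref{lem:affine}.
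\end{proof}

We now compare the path with its reverse. Put
$$
c^+_\tau=c(\,\cdot\,;H^{-\tau/2,\tau/2})-\tau\max S,\qquad
c^-_\tau=c(\,\cdot\,;H^{\tau/2,-\tau/2})+\tau\min S,
$$
and $n_\tau=c^+_\tau\sqcap c^-_\tau$. Both $c^\pm_\tau$ are affine families,
and $c_0^\pm=n_0=\ell_0$.

\begin{prop}\label{prop:unit}
$n_2(1)\ge0$.
\end{prop}

\begin{proof}
The norm $n_\tau$ is the quotient of an affine family on $V\oplus V$ by a fixed
subspace. So $\vol n_\tau$ is concave by Proposition \ref{prop:alg}(1), and
$\vol n_0=0$. Apply the second inequality of Proposition \ref{prop:smith} to
$$
H_+=H^{0,1}-\max S,\qquad H_-=H^{0,-1}+\min S .
$$
By (\ref{eq:double}) and Proposition \ref{prop:linear}, for the path and its
reverse, the total bar lengths cancel from the two sides. What remains is
$\vol n_2\ge2\vol n_1$. Hence $\vol n_\tau$ is linear, and Proposition
\ref{prop:alg}(1) shows that $n_\tau(1)$ is convex. It vanishes at $\tau=0$. So
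it suffices to prove $n_\tau(1)\ge-O(\tau^2)$ for small $\tau$.

Let $S_+=S-\max S$ and $S_-=\min S-S$. Since $H_t=S+O(t)$, we have
$c^\pm_\tau=c(\,\cdot\,;\tau S_\pm)+O(\tau^2)$, uniformly on $V\setminus\{0\}$.
The Morse functions $-S_\pm$ have minimum zero, so $c(p;-\tau S_\pm)\le0$ by
(\ref{eq:point}). If $1=w_++w_-$, then $p=w_+*p+w_-*p$, and
\begin{align*}
0=\ell_0(p)&\le\max_\pm\ell_0(w_\pm*p)
\le\max_\pm\big(c(w_\pm;\tau S_\pm)+c(p;-\tau S_\pm)\big)\\
&\le\max_\pm c^\pm_\tau(w_\pm)+O(\tau^2).
\end{align*}
Minimizing over the decompositions gives the claim.
\end{proof}

\noindent\textit{Proof of Theorem \ref{thm:A}.}
Let $a*b=1$, and put
$$
d=c(a;H^{0,1})+c(b;H^{1,0})-\osc S=c^+_1(a)+c^-_1(b).
$$
Expand $a=\sum a_i$ along a basis exhibiting $c^+_\tau$ as an affine family,
and $b=\sum b_j$ along such a basis for $c^-_\tau$. Then
$$
\ell_0(a_i)+c_2^+(a_i)=2c^+_1(a_i)\le2c^+_1(a),\qquad
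\ell_0(b_j)+c_2^-(b_j)\le2c^-_1(b).
$$
The triangle inequality, with one Hamiltonian equal to zero, gives
$$
c_2^+(a_i*b_j)\le c_2^+(a_i)+\ell_0(b_j),\qquad
c_2^-(a_i*b_j)\le\ell_0(a_i)+c_2^-(b_j).
$$
The two right sides add up to at most $2d$, so one of them is at most $d$.
Hence $n_2(a_i*b_j)\le d$ for all $i,j$. Since $1=\sum a_i*b_j$, Proposition
\ref{prop:unit} yields $0\le n_2(1)\le d$. This is (\ref{eq:A}).

The Hamiltonians $H^{1,0}$ and $\overline{H^{0,1}}$ generate homotopic paths
and have the same mean value. So Lemma \ref{lem:loop} and (\ref{eq:A}) give
$\gamma(K)\ge\osc S$ for every $K$ generating $\phi_1$. Therefore
$$
\osc S\le\gamma(\phi_1)\le\|\phi_1\|_{Hofer}\le\|H^{0,1}\|=\osc S .
$$
\qed

\section{The Proof of Theorem \ref{thm:B} and its Corollaries}

Give $T^*M$ the form $dq\wedge dp$; the other sign would replace $S$ by $-S$.
We first recall the Hamilton--Jacobi formula. Let $E_t$ be a smooth path in
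$\D$, and write
$$
\Phi^{-1}(m,dE_t(m))=(\chi_t(m),\psi_t(m)).
$$
Then $\chi_t$ and $\psi_t$ are diffeomorphisms of $M$, and
$\phi_{E_t}=\psi_t\chi_t^{-1}$. Contracting the symplectic form with the
velocity of this Lagrangian isotopy gives a one-form on the Lagrangian that is
independent of the parametrization. In the chart it is $-d\dot E_t$. In
$M\times M$ it is $\psi_t^*(\iota_{X_t}\omega)$, where $X_t$ generates
$\phi_{E_t}$. Hence the path $\phi_{E_t}$ is generated by
\begin{equation}\label{eq:HJ}
\dot E_t\circ\psi_t^{-1}.
\end{equation}

\noindent\textit{Proof of Theorem \ref{thm:B}.}
Exchanging the factors takes the graph of a map to the graph of its inverse.
Since $\Phi$ is symmetric, $-\D=\D$ and $\phi_{-S}=\phi_S^{-1}$.

Suppose first that $S$ is Morse, and put $\phi_t=\phi_{tS}$ for $|t|\le1$. By
(\ref{eq:HJ}) this path is generated by $H_t=S\circ\psi_t^{-1}$. Here
$\psi_0=\id$, and every $\psi_t$ fixes the critical points of $S$. This gives
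conditions (1) and (2) of Definition \ref{def:straight}. Fixed points of
$\phi_t\phi_s^{-1}$ correspond to intersections of $\gra(s\,dS)$ with
$\gra(t\,dS)$. For $s\ne t$ these are the critical points of $S$, and the
intersections are transverse. This gives (3), and (4) was noted above. So
Theorem \ref{thm:A} applies.

For general $S\in\D$, choose Morse functions $S_k\in\D$ converging smoothly to
$S$. The Hamiltonians (\ref{eq:HJ}) converge uniformly, so
$\phi_{S_k}\to\phi_S$ in the Hofer metric. Both norms are continuous in this
metric, and the equalities pass to the limit. Finally, the Hofer length of the
path is $\osc S$, and its spectral length lies between $\gamma(\phi_S)$ and its
Hofer length. \qed

\medskip\noindent\textit{Proof of Corollary \ref{cor:C}.}
The set is path-connected because $\D$ is star-shaped. A Hamiltonian
diffeomorphism $C^1$-close to $\phi_S$ corresponds to a closed one-form $\alpha$
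that is $C^1$-close to $dS$. The forms $t\alpha$ define a symplectic isotopy
with Hamiltonian endpoint. Its flux, which is $\pm[\alpha]$, is small and lies
in the flux group. That group is discrete by Ono's theorem \cite{Ono}, so
$\alpha$ is exact, with a primitive in $\D$. This proves openness.

Put $R=S_1-S_0$. As above, we may perturb $S_1$ and assume that $R$ is Morse.
For $r\in[0,1]$, let $F^r$ be the Hamiltonian (\ref{eq:HJ}) of the path
$$
t\longmapsto\phi_{rS_0+tR}\,\phi_{rS_0}^{-1},\qquad t\in[0,1].
$$
The graphs of $r\,dS_0$ and $r\,dS_0+dR$ meet transversally, exactly over the
critical points of $R$. The intersection over a critical point $x$ lies on all
the intermediate graphs. It therefore gives a constant orbit of $F^r$, of
action $R(x)$. Thus $F^r$ is nondegenerate, and its spectrum is independent of
$r$. The same holds for $\overline{F^r}$.

Now $F^0$ generates half of the straight path with profile $R$. By
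(\ref{eq:const}) and (\ref{eq:A}),
$$
c(a;F^1)+c(b;\overline{F^1})\ge\osc R\qquad\text{whenever }a*b=1 .
$$
Lemma \ref{lem:loop} gives $\gamma(\phi_{S_1}\phi_{S_0}^{-1})\ge\osc R$, while
$\|F^1\|=\osc R$.

The hypothesis holds when $S_0$ and $S_1$ are both near one point of $\D$,
since $\D$ is open and star-shaped. It also holds for $S_0,S_1\in\mathcal C$,
because $tS_1+(r-t)S_0$ lies in $\mathcal C$ if $t\le r$ and in
$\mathcal C-\mathcal C$ if $t\ge r$. \qed

\medskip\noindent\textit{Proof of Corollary \ref{cor:D}.}
It suffices to approximate $H$ uniformly by Morse functions whose flows, for
$|t|\le1$, are straight. We use the flattening argument of Usher \cite{U}.

The critical values of $H$ form a compact set of measure zero. So there are a
smooth function $f$ and $\epsilon>0$ such that $0\le f'\le1-\epsilon$, the
derivative $f'$ vanishes near the critical values, and $G=f\circ H$ is as close
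to $H$ as we wish. A nonconstant orbit of $G$ is an orbit of $H$ slowed by a
factor at most $1-\epsilon$. Hence $G$ has no nonconstant contractible orbit of
period at most $2$. At a critical point of $G$ we have $f'(H)=0$. Since
$f'\ge0$, also $f''(H)=0$ there, so the Hessian of $G$ vanishes.

Let $G_k\to G$ smoothly, with $G_k$ Morse. The Hessians of $G_k$ at its
critical points tend to zero. So for large $k$ these points are nondegenerate
orbits of every period in $(0,2]$. Suppose that infinitely many $G_k$ have a
nonconstant contractible orbit of period at most $2$. After iteration the
periods lie in $[1,2]$. A subsequence converges to a contractible periodic
orbit of $G$, which must be a critical point. In a small coordinate ball around
that point, $X_{G_k}$ has Lipschitz constant less than $\pi$ for large $k$.
But a nonconstant periodic orbit of a vector field on a Euclidean ball with
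Lipschitz constant $C$ has period at least $2\pi/C$, by Yorke's theorem
\cite{Y}. This is a contradiction. Thus the flow of $G_k$ is straight with
profile $G_k$, and Theorem \ref{thm:A} applies.

For sharpness, take the unit sphere, of area $4\pi$. The rotation $R_\alpha$ by
an angle $\alpha>0$ about the vertical axis is generated by a height function
of oscillation $2\alpha$, whose nonconstant orbits have period $2\pi/\alpha$.
For $\pi<\alpha<2\pi$, rotation in the other direction has length
$4\pi-2\alpha<2\alpha$. \qed

\bigskip
\begin{center}
\textsc{Concluding Remarks}
\end{center}
\smallskip

The symmetry of the chart cannot be dropped from Theorem \ref{thm:B}. We show
that for general charts the constant in (\ref{eq:old}) is optimal.

On the unit sphere, where $\sigma=4\pi$, define $\Phi(x,y)=(m,p)$ for $y\ne-x$
by
$$
m=\frac{x+y}{|x+y|},\qquad m\times p=\pm(y-x),\qquad p\perp m .
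$$
This is an $SO(3)$-equivariant diffeomorphism onto $\{|p|<2\}$. With the
appropriate sign it intertwines the moment maps. The generic orbits are
hypersurfaces, so the moment map determines the symplectic form, and $\Phi$ is
a symmetric chart.

Let $0<\alpha<\pi$. The map sending $x$ to the midpoint $m$ of $x$ and
$R_\alpha x$ is a diffeomorphism. So $\Phi(\gra R_\alpha)=\gra dS_\alpha$ for
some function $S_\alpha$. Let $z$ be the height of $m$. The chord $w=y-x$ is
horizontal. Its length is at most $2\sin(\alpha/2)$ and decreases as $|z|$
increases. On $\gra(t\,dS_\alpha)$, with $|t|\le1$, the two points $x$ and $y$
over $m$ both have height
$$
z\sqrt{1-t^2|w|^2/4}.
$$
The derivative of this function of $z$ is at least $\cos(\alpha/2)>0$. It is
the Jacobian of the rotation equivariant maps $m\mapsto x$ and $m\mapsto y$,
which are therefore diffeomorphisms. So $S_\alpha\in\D$. Theorem \ref{thm:B}
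and Corollary \ref{cor:D} give $\osc S_\alpha=2\alpha$.

Now recenter the chart. Compose $(x,y)\mapsto\Phi(x,R_\alpha^{-1}y)$ with
fiberwise translation by $dS_\alpha$. This takes the diagonal to the zero
section, and after composing with a cotangent lift it is a Weinstein chart. In
it $R_{2\alpha}$ is engulfable, through the path
$R_\alpha\phi_{(2t-1)S_\alpha}$, and its generating function has oscillation
$4\alpha$. For $\alpha>\pi/2$, however,
$$
\|R_{2\alpha}\|_{Hofer}\le4\pi-4\alpha<4\alpha,
$$
and $4\alpha$ can be arbitrarily close to $\sigma/2$. The case $\alpha=\pi/2$
shows that the half-turn is engulfable, which was left open in \cite{Sp}. It is
not engulfable in any symmetric chart, since $\phi_S=\phi_S^{-1}=\phi_{-S}$
forces $dS=0$.

This example concerns a competing homotopy class. For a chart that is not
symmetric, Lemma \ref{lem:local} and the concavity of the total bar length
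remain valid, but we have no substitute for (\ref{eq:double}). We do not know
whether $\{\phi_{tS}\}$ is then always minimal within its own homotopy class.

\end{document}
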